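# Constant scalar curvature on varieties of maximal Albanese dimension

Claude

*Autonomous unpublished manuscript*

Let $X$ be a smooth complex projective variety. Two real $(1,1)$-classes on $X$ are called numerically equivalent if they have the same degree on every curve. If a reductive group acts on $X$, then by a theorem of Heinzner and Migliorini (see [H-M]) the semistable set of any moment map is the semistable set of an ample line bundle. The decisive point of their proof is that numerically equivalent Kähler classes lead to the same semistable sets.

The scalar curvature is a moment map in infinite dimensions (see [F], [Do]). Its zeros are the Kähler metrics of constant scalar curvature, or cscK metrics for short, and a basic question is which varieties carry such a metric in some Kähler class. For varieties which are not uniruled there are two main sources of examples.

(i) A cscK metric exists if the canonical bundle is nef (see [J-S-S] for the semiample case and [SD1], [So] in general).

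(ii) Under assumptions on the automorphisms, existence passes to blow-ups of points [A-P] and of submanifolds [S-S], and to resolutions of Fano type [B-J-T].

Recently Sjöström Dyrefelt [SD2] showed that every birational class contains at least one smooth model with a cscK metric. In all of these results the model is minimal or is obtained by a modification of a special kind. They do not reach an arbitrary smooth model, which is linked to a minimal one by flips as well as by contractions.

We show that the scalar curvature, unlike a finite dimensional moment map, distinguishes between numerically equivalent classes. For a large family of birational classes this extra freedom is enough to treat every smooth model. Below, generically finite means generically finite onto the image.

**Existence Theorem.** *Let $X$ be a smooth projective variety and $f:X\to A$ a generically finite morphism to an abelian variety whose simple factors are pairwise non-isogenous. Then $X$ carries a Kähler metric of constant scalar curvature. More precisely, if $H$ is ample on $X$ and $\Theta$ is ample on $A$, then for all sufficiently large $m$ the polarisation $H+mf^*\Theta$ is numerically equivalent to the class of such a metric.*

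Nothing is assumed about the nefness of the canonical bundle or about the exceptional set of $f$. Thus every smooth projective variety of maximal Albanese dimension has a cscK metric, provided that no simple factor of its Albanese variety is repeated. In sec. 4 the condition on $A$ is weakened and put into a topological form. Since it is inherited by generically finite covers, there is a consequence for all varieties.

**Corollary.** *Every $n$-dimensional projective variety $Y$ has a finite cover $Y'$ of degree at most $2^n$ with the following property. Every $n$-dimensional smooth projective variety which admits a dominant rational map to $Y'$ carries a cscK metric.*

The proof rests on a general result, the Boundary Theorem of sec. 4. It produces cscK metrics near those points of the boundary of the Kähler cone at which $X$ loses its volume while no proper subvariety does. The analytic input consists of theorems of Chen and Cheng, G. Chen, Demailly, and Demailly and Păun, which are recalled in the first two sections.

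## 1. Kähler classes

In sections 1, 2 and 5–7, $X$ is a connected compact Kähler manifold of dimension $n\ge2$. A class is an element of $H^{1,1}(X,\mathbb R)$, and $K_X$ stands for the first Chern class of the canonical bundle. A subvariety $V$ is an irreducible closed analytic subset of positive dimension. Its dimension is always denoted by $p$, and it is called proper if $V\neq X$. Numerical equivalence is written $\equiv$.

Fix a Kähler form $\kappa$, use the same letter for its class and put $\deg V:=\kappa^p\cdot V$. Fix also a norm on $H^{1,1}(X,\mathbb R)$. Comparing smooth representatives of a basis pointwise with $\kappa$, one finds a constant $M$ such that

$$|\gamma_1\cdots\gamma_p\cdot V|\le M\,\|\gamma_1\|\cdots\|\gamma_p\|\,\deg V \tag{1}$$

for all classes $\gamma_i$ and all $V$.

A class is nef if it is a limit of Kähler classes. It is big if it contains a closed current $T\ge\delta\kappa$ for some $\delta>0$. Let $\mathcal P$ be the set of classes $\gamma$ with $\gamma^p\cdot V>0$ for all subvarieties $V$, including $V=X$.

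**Theorem 1** ([D-P], Theorem 0.1). *The Kähler cone is a connected component of $\mathcal P$. In particular, a nef class which lies in $\mathcal P$ is Kähler.* $\square$

**Theorem 2** ([P]; for $\beta=0$ see [D-P]). *If $\alpha$ and $\beta$ are nef and $\alpha^n>n\,\alpha^{n-1}\cdot\beta$, then $\alpha-\beta$ is big.* $\square$

We set $dd^c:=\frac{i}{2\pi}\partial\bar\partial$. Lelong numbers $\nu(T,x)$ are normalised so that $dd^c\log|z_1|^2$ has Lelong number $1$ at the origin.

**Theorem 3** ([De1]; see also [D-P], Theorem 3.2). *Let $T$ be a closed positive $(1,1)$-current. In the class of $T$ there are closed currents $T_k\ge-\varepsilon_k\kappa$ with analytic singularities, where $\varepsilon_k\to0$, whose Lelong numbers do not exceed those of $T$ and converge to them uniformly. The current $T_k$ is smooth outside the analytic set on which its Lelong numbers are positive.* $\square$

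Consequently, if $\gamma$ is big and $\beta$ is any class, then for small $\delta>0$ the class $\gamma-\delta\beta$ contains a closed positive current which is smooth outside a nowhere dense analytic set.

**Lemma 1.** *Let $\gamma$ and $\beta$ be nef. Assume that $\gamma-\beta$ contains a closed positive current which is smooth outside an analytic set $W$. Then $\gamma^p\cdot V\ge\beta^p\cdot V$ for every subvariety $V\not\subset W$.*

*Proof.* The current can be pulled back to a Kähler desingularisation of $V$. There it has non-negative intersection with every product of $p-1$ nef classes. Now use $\gamma^p-\beta^p=(\gamma-\beta)\sum_i\gamma^i\beta^{p-1-i}$. $\square$

**Lemma 2.** *Let $\eta$ be nef and let $W\subset X$ be an analytic set such that $\eta^p\cdot V>0$ for all subvarieties $V\subset W$. Then there is a $c>0$ such that $\eta^p\cdot V\ge c\deg V$ for all subvarieties $V\subset W$.*

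*Proof.* We use induction on $\dim W$ and may assume that $W$ is irreducible and of positive dimension. Let $\pi:\tilde W\to W$ be a Kähler desingularisation. By Theorem 2 the class $\pi^*\eta$ is big. Hence for some $\delta>0$ the class $\pi^*(\eta-\delta\kappa)$ contains a closed positive current which is smooth outside a nowhere dense analytic set.

Let $W'\subsetneq W$ be an analytic set which contains the image of this set and outside of which $\pi$ is an isomorphism. If $V\not\subset W'$, then Lemma 1, applied to the strict transform of $V$, gives $\eta^p\cdot V\ge\delta^p\deg V$. The subvarieties of $W'$ are covered by the induction hypothesis. $\square$

## 2. The Mabuchi functional

Let $\omega$ be a Kähler form. We denote its class by the same letter and put $v:=\int_X\omega^n$. All functionals below are defined on the set of smooth functions $\varphi$ with $\omega_\varphi:=\omega+dd^c\varphi>0$. They do not change if a constant is added to $\varphi$. Set

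$$I(\varphi):=\frac1v\int_X\varphi\,(\omega^n-\omega_\varphi^n),\qquad \mathrm{Ent}(\varphi):=\frac1v\int_X\log\frac{\omega_\varphi^n}{\omega^n}\;\omega_\varphi^n .$$

For a closed real $(1,1)$-form $\gamma$ let $c_\gamma:=n\,\gamma\cdot\omega^{n-1}/v$. Define $\mathcal J_\gamma$ by $\mathcal J_\gamma(0)=0$ and

$$d\mathcal J_\gamma(\varphi)\,\psi=\frac1v\int_X\psi\,\bigl(n\,\gamma\wedge\omega_\varphi^{n-1}-c_\gamma\,\omega_\varphi^n\bigr).$$

This functional is linear in $\gamma$. We have $\mathcal J_{dd^cu}(\varphi)=\frac1v\int_Xu\,(\omega_\varphi^n-\omega^n)$, so up to a bounded term $\mathcal J_\gamma$ depends only on the class of $\gamma$. Moreover $\mathcal J_\omega$ is Aubin's functional $I-J$, and therefore $0\le\mathcal J_\omega\le I$.

Let $\mathrm{Ric}\,\omega=-dd^c\log\omega^n$, which represents $-K_X$. By the formula of Chen and Tian (see [Ch]) the Mabuchi functional, whose critical points are the cscK metrics, is

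$$\mathcal M=\mathrm{Ent}+\mathcal J_{-\mathrm{Ric}\,\omega}.$$

**Theorem 1** ([C-C]). *If $\mathcal M\ge\delta I-B$ for some constants $\delta>0$ and $B$, then the class $\omega$ contains a cscK metric.* $\square$

For a class $\gamma$ and a subvariety $V$ put

$$j_\gamma(V):=\bigl(c_\gamma\,\omega^p-p\,\gamma\cdot\omega^{p-1}\bigr)\cdot V .$$

This number is linear in $\gamma$. Furthermore $j_\gamma(X)=0$ and $j_\omega(V)=(n-p)\,\omega^p\cdot V$.

**Theorem 2** ([C], Theorem 1.1). *Let $\chi$ be a Kähler form. If there is an $\varepsilon>0$ such that $j_\chi(V)\ge\varepsilon\,(n-p)\,\omega^p\cdot V$ for all subvarieties $V$, then $\mathcal J_\chi$ is bounded from below.* $\square$

We also need the uniform version of Skoda's integrability theorem.

**Theorem 3** ([Z]). *Suppose that all Lelong numbers of all closed positive currents in the class $\omega$ are at most $\nu$. If $a>0$ and $a\nu<1$, then the integrals $\int_Xe^{-a\varphi}\omega^n$ are uniformly bounded on the set of $\omega$-plurisubharmonic functions $\varphi$ with $\sup\varphi=0$.* $\square$

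These results combine to give the following criterion. The idea of using Tian's $\alpha$-invariant [T] to pay for a multiple of $\omega$ which is added to $K_X$ is taken from Li, Shi and Yao [L-S-Y].

**Lemma.** *Let $\omega$ be a Kähler class, $C>0$ and $\chi:=K_X+C\omega$. Assume that*

(a) *$\chi$ is a Kähler class,*

(b) *$j_\chi(V)\ge\omega^p\cdot V$ for every proper subvariety $V$, and*

(c) *all Lelong numbers of closed positive currents in the class $\omega$ are at most $1/(C+2)$.*

*Then $\omega$ contains a cscK metric.*

*Proof.* Let $a:=C+1$ and normalise $\varphi$ by $\sup\varphi=0$. Jensen's inequality for the probability measure $\omega_\varphi^n/v$ gives

$$\mathrm{Ent}(\varphi)\ge\frac av\int_X(-\varphi)\,\omega_\varphi^n-\log\Bigl(\frac1v\int_Xe^{-a\varphi}\omega^n\Bigr).$$

The first term on the right is at least $aI(\varphi)$. The logarithm is bounded from above by (c) and Theorem 3. By (a), (b) and Theorem 2 with $\varepsilon=1/n$, the functional $\mathcal J_\chi$ is bounded from below. Hence

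$$\mathcal M=\mathrm{Ent}+\mathcal J_\chi-C\,\mathcal J_\omega+O(1)\ge(a-C)\,I-B=I-B$$

for some constant $B$, and Theorem 1 applies. $\square$

## 3. Classes of square zero on abelian varieties

Call an abelian variety $A$ *cyclic* if there is a $u\in H_1(A,\mathbb Q)$ which does not lie in $H_1(B,\mathbb Q)$ for any abelian subvariety $B\ne A$. By Poincaré's reducibility theorem it is equivalent to require that no non-zero endomorphism of $A$ annihilates $u$. This property depends only on the isogeny class of $A$. For the facts on abelian varieties which are used here see [B-L].

Suppose that $A$ is isogenous to $\prod B_i^{k_i}$, where the $B_i$ are simple and pairwise non-isogenous, and let $D_i:=\mathrm{End}(B_i)\otimes\mathbb Q$. Then $\mathrm{End}(A)\otimes\mathbb Q=\prod M_{k_i}(D_i)$. The annihilator of $u$ is zero exactly when, for every $i$, its $k_i$ components in $H_1(B_i,\mathbb Q)$ are linearly independent over the division algebra $D_i$. Thus $A$ is cyclic if and only if

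$$k_i\le\frac{2\dim B_i}{\dim_{\mathbb Q}D_i}\qquad\text{for all } i .$$

The right hand side is a positive integer. In particular, $A$ is cyclic if its simple factors are pairwise non-isogenous.

**Proposition.** *Let $\Theta$ be an ample class on an abelian variety $A$. Then $A$ is cyclic if and only if there is a class $\rho\in H^{1,1}(A,\mathbb R)$ with*

$$\rho^2=0\qquad\text{and}\qquad\rho\equiv\Theta .$$

*Proof.* Let $g:=\dim A$. For $g=1$ both statements hold, so assume that $g\ge2$. Write $A=U/\Lambda$ and let $\langle\ ,\ \rangle$ be the Hermitian inner product on $U$ which corresponds to $\Theta$. It identifies $H^{1,1}(A,\mathbb R)$ with the space of self-adjoint endomorphisms of $U$, and $\Theta$ with the identity. A class has square zero if and only if its rank is at most one.

The real algebra $R:=\mathrm{End}(A)\otimes\mathbb R\subset\mathrm{End}_{\mathbb C}(U)$ is closed under taking adjoints. Its self-adjoint part $N$ is the real span of the divisor classes. By the hard Lefschetz theorem and the Lefschetz theorem on $(1,1)$-classes, the classes of curves span the space $\Theta^{g-2}\cdot N$. Furthermore

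$$\gamma\cdot D\cdot\Theta^{g-2}=\frac{\Theta^g}{g(g-1)}\,\bigl(\operatorname{tr}\gamma\,\operatorname{tr}D-\operatorname{tr}(\gamma D)\bigr),$$

and $D\mapsto(\operatorname{tr}D)\,\mathrm{id}-D$ is a linear automorphism of $N$. So $\gamma\equiv0$ if and only if $\operatorname{tr}(\gamma P)=0$ for all $P\in N$. In particular, the class $\rho_e:=\langle\,\cdot\,,e\rangle\,e$ of a vector $e\in U$ is numerically equivalent to $\Theta$ if and only if

$$\langle Pe,e\rangle=\operatorname{tr}P\qquad\text{for all }P\in N. \tag{2}$$

Assume that $A$ is cyclic and choose $u\in\Lambda$ with zero annihilator. The injective homomorphism $\mathrm{End}(A)\to\Lambda$, $x\mapsto xu$, stays injective after tensoring with $\mathbb R$. Thus $xu\ne0$ for every non-zero $x\in R$.

The trace form is positive definite on $N$, so there is an $a\in N$ with $\langle Pu,u\rangle=\operatorname{tr}(aP)$ for all $P\in N$. Let $\lambda$ be an eigenvalue of $a$ and $P$ the orthogonal projection onto its eigenspace. As a real polynomial in $a$, the projection $P$ lies in $N$, and

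$$\lambda\operatorname{rank}P=\langle Pu,u\rangle=\|Pu\|^2>0 .$$

Hence $a$ is positive definite and $b:=a^{-1/2}$ belongs to $N$. The vector $e:=bu$ satisfies (2), because

$$\langle Pe,e\rangle=\langle bPb\,u,u\rangle=\operatorname{tr}(a\,bPb)=\operatorname{tr}P .$$

Conversely, let $\rho^2=0$ and $\rho\equiv\Theta$. Since $\operatorname{tr}\rho=g>0$, we have $\rho=\rho_e$ for some $e$. By (2), $\|xe\|^2=\operatorname{tr}(x^*x)$ for $x\in R$, so the map $x\mapsto xe$ is injective on $R$. This is an open condition on $e$. It is therefore satisfied by some vector in $\Lambda\otimes\mathbb Q$. $\square$

## 4. The main results

We prove the theorem of the introduction in the following form.

**Existence Theorem.** *Let $X$ be a smooth projective variety and $f:X\to A$ a generically finite morphism to a cyclic abelian variety. Let $H$ be an ample class on $X$ and $\Theta$ an ample class on $A$. Then for all sufficiently large $m$ there is a cscK metric on $X$ whose class is numerically equivalent to $H+mf^*\Theta$.*

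*Remark.* Such a morphism exists if and only if there is a class $u\in H^1(X,\mathbb Z)$ which is non-zero on the normalisation of every curve through a very general point of $X$. In the language of [K], this says that $X$ has a generically large infinite cyclic covering.

Indeed, given $u$, the smallest rational sub-Hodge structure which contains it is $H^1(A,\mathbb Q)$ for a quotient $A$ of the Albanese variety. The dual of $A$ is cyclic by construction, hence so is $A$. The map $X\to A$ is generically finite, because $u$ vanishes on the curves which it contracts. Conversely, if $A$ is cyclic, then some class in $H^1(A,\mathbb Z)$ lies in no proper sub-Hodge structure. Its pull back is non-zero on the normalisation of every curve which is not contracted by $f$.

By Theorem 1 of sec. 1, at every boundary point of the Kähler cone some subvariety has volume zero. We consider the points where $X$ is the only such subvariety. A nef class $\eta$ on a compact Kähler manifold $X$ is called *collapsing* if

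$$\eta^n=0\qquad\text{and}\qquad\eta^p\cdot V>0\quad\text{for every proper subvariety }V .$$

It is called *uniformly collapsing* if in addition there is a $c>0$ such that $\eta^p\cdot V\ge c\deg V$ for every proper subvariety $V$.

**Boundary Theorem.** *Let $\eta$ be a collapsing class on a connected compact Kähler manifold $X$ of dimension $n\ge2$, and assume that $K_X\cdot\eta^{n-1}>0$.*

(i) *If $\eta$ is uniformly collapsing, then every Kähler class sufficiently close to $\eta$ contains a cscK metric.*

(ii) *If $X$ is projective, then for all sufficiently small $t>0$ the class $\eta+tK_X$ is Kähler and contains a cscK metric.*

The condition $K_X\cdot\eta^{n-1}>0$ holds automatically if a positive multiple of $K_X$ is the class of a non-zero effective divisor.

The Boundary Theorem is proved by checking the three conditions of the Lemma in sec. 2. Conditions (a) and (c) are treated in sec. 5, and condition (b) in sections 6 and 7. In the last two sections we find uniformly collapsing classes by moving an ample class in a numerically trivial direction.

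## 5. Collapsing classes

In this section $\eta$ is a collapsing class. The first lemma is an application of Demailly's self-intersection inequality [De1], and we include the short argument. Related uses of that inequality can be found in [V] and [C-D-V].

**Lemma 1.** *All Lelong numbers of a closed positive current $T$ in the class $\eta$ are zero.*

*Proof.* By Siu's theorem the sets $E_b:=\{x;\ \nu(T,x)\ge b\}$, $b>0$, are nowhere dense analytic sets. Suppose that they are not all empty. Let $q$ be the smallest codimension which occurs among their irreducible components, and let $Z\subset E_b$ be a component of codimension $q$. It may be a point.

Take $T_k$ as in Theorem 3 of sec. 1 and set $S_k:=T_k+\varepsilon_k\kappa\ge0$. The singular set of $S_k$ is analytic and lies in the countable union of the sets $E_{1/i}$. So its codimension is at least $q$. Therefore $S_k^q$ is a well defined closed positive current in the class $(\eta+\varepsilon_k\kappa)^q$, and $\nu(S_k^q,x)\ge\nu(S_k,x)^q$ (see [De2]).

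For large $k$ we have $\nu(S_k,x)\ge b/2$ on $Z$. Siu's decomposition then gives $S_k^q\ge(b/2)^q\,[Z]$. Since $\eta$ is nef, it follows that

$$(\eta+\varepsilon_k\kappa)^q\cdot\eta^{n-q}\ge(b/2)^q\,\eta^{n-q}\cdot Z .$$

The right hand side is positive, also when $Z$ is a point, and it does not depend on $k$. The left hand side tends to $\eta^n=0$, which is a contradiction. $\square$

**Corollary.** *For every $\nu>0$ there is a neighbourhood of $\eta$ such that all Lelong numbers of closed positive currents with class in this neighbourhood are at most $\nu$.*

*Proof.* Otherwise there are closed positive currents $T_k$, whose classes tend to $\eta$, and points $x_k$ with $\nu(T_k,x_k)>\nu$. The masses of the $T_k$ are bounded. After passing to a subsequence, $x_k\to x$ and $T_k$ converges weakly to a closed positive current $T$ in the class $\eta$. Lelong numbers are upper semicontinuous in the current and the point jointly. So $\nu(T,x)\ge\nu$, contrary to Lemma 1. $\square$

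**Lemma 2.** *If $K_X\cdot\eta^{n-1}>0$, then $\eta+tK_X$ is a Kähler class for all sufficiently small $t>0$.*

*Proof.* Choose $r>0$ such that $K_X+r\kappa$ is Kähler. The nef classes $\alpha:=\eta+t(K_X+r\kappa)$ and $\beta:=tr\kappa$ satisfy

$$\alpha^n-n\,\alpha^{n-1}\cdot\beta=nt\,K_X\cdot\eta^{n-1}+O(t^2).$$

By Theorem 2 of sec. 1 the class $\eta+t_0K_X$ is therefore big for some $t_0>0$. Choose $\delta>0$ and a nowhere dense analytic set $W$ such that $\eta+t_0K_X-\delta\kappa$ contains a closed positive current which is smooth outside $W$.

Let $0<t\le t_0$ and suppose that $\eta+tK_X$ is not Kähler. Since $\eta+tK_X+tr\kappa$ is Kähler, there is an $s\in[0,tr]$ such that

$$\gamma:=\eta+tK_X+s\kappa$$

is nef and not Kähler. We claim that $\gamma\in\mathcal P$ if $t$ is small. This contradicts Theorem 1 of sec. 1.

For $V\subset W$ we have $\eta^p\cdot V\ge c\deg V$ by Lemma 2 of sec. 1. Since $\|\gamma-\eta\|=O(t)$, inequality (1) gives $\gamma^p\cdot V>0$ for all these $V$ as soon as $t$ is small. For the remaining subvarieties write

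$$\gamma=\tfrac t{t_0}\,(\eta+t_0K_X-\delta\kappa)+\beta',\qquad\beta':=\bigl(1-\tfrac t{t_0}\bigr)\eta+\bigl(s+\tfrac{t\delta}{t_0}\bigr)\kappa .$$

The class $\beta'$ is Kähler. So Lemma 1 of sec. 1 gives $\gamma^p\cdot V\ge\beta'^{\,p}\cdot V>0$ for every $V\not\subset W$, including $V=X$. $\square$

## 6. The uniform case

*Proof of part (i) of the Boundary Theorem.* By Lemma 2 of sec. 5 there is a $C>0$ such that $K_X+C\eta$ is Kähler. Fix this constant. Let $\omega$ be a Kähler class close to $\eta$ and $\chi:=K_X+C\omega$. We check the conditions of the Lemma in sec. 2.

Condition (a) holds because the Kähler cone is open. Condition (c) holds by the Corollary in sec. 5.

Since $\eta$ is uniformly collapsing, (1) provides positive constants $c_1$ and $c_2$ such that

$$\omega^p\cdot V\ge c_1\deg V\qquad\text{and}\qquad p\,\chi\cdot\omega^{p-1}\cdot V\le c_2\deg V$$

for all $\omega$ near $\eta$ and all proper subvarieties $V$. Thus

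$$j_\chi(V)\ge\bigl(c_\chi-c_2/c_1\bigr)\,\omega^p\cdot V .$$

As $\omega$ tends to $\eta$ inside the Kähler cone, $\chi\cdot\omega^{n-1}$ tends to $K_X\cdot\eta^{n-1}>0$, while $\omega^n$ tends to zero through positive values. Hence $c_\chi=n\,\chi\cdot\omega^{n-1}/\omega^n$ tends to $+\infty$, and (b) holds near $\eta$. $\square$

*Example.* Let $T$ be a complex torus of dimension $n\ge2$ without proper subvarieties. Let $X$ be a compact Kähler manifold and $f:X\to T$ a bimeromorphic morphism which is not an isomorphism. Denote by $\theta$ the pull back of a Kähler class of $T$.

Every proper subvariety $V$ of $X$ is contracted to a point, so $(\kappa-s\theta)^p\cdot V=\deg V$ for all $s$. The point at which the ray $\kappa-s\theta$, $s\ge0$, leaves the Kähler cone is therefore uniformly collapsing. Since $K_X$ is the class of a non-zero effective divisor, $X$ carries a cscK metric.

This way of exhausting the volume on manifolds with few subvarieties is familiar from symplectic packing problems (see [L-M-S], [E-V]). On a projective manifold, numerical equivalence will serve as a substitute for the absence of subvarieties.

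## 7. The projective case

Let $X$ be projective and let $\eta$ be a collapsing class. The following estimate takes the place of uniformity.

**Lemma.** *For every Kähler class $\chi_0$ there is a $c>0$ such that $\eta^{p-1}\cdot\chi_0\cdot V\ge c\deg V$ for all subvarieties $V$.*

*Proof.* Choose finitely many smooth hyperplane sections $H_i$ of $X$ with empty intersection, and let $H$ be their class. By Theorem 1 of sec. 1 the restriction of $\eta$ to each $H_i$ is Kähler. Choose $\delta\in(0,1)$ such that $\chi_0-\delta H$, $H-\delta\kappa$ and all restrictions $(\eta-\delta\kappa)|_{H_i}$ are Kähler.

Given $V$, pick $i$ with $V\not\subset H_i$. Then $H_i\cdot V$ is an effective cycle on $H_i$, and

$$\eta^{p-1}\cdot\chi_0\cdot V\ge\delta\,\eta^{p-1}\cdot H_i\cdot V\ge\delta^p\,\kappa^{p-1}\cdot H_i\cdot V\ge\delta^{n+1}\deg V .\qquad\square$$

*Proof of part (ii) of the Boundary Theorem.* By Lemma 2 of sec. 5 we may fix $t_1>0$ such that $\chi_0:=\eta+t_1K_X$ is Kähler. For $0<\varepsilon\le1$ consider the Kähler class

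$$\omega:=\eta+\varepsilon\chi_0=(1+\varepsilon)\Bigl(\eta+\frac{\varepsilon t_1}{1+\varepsilon}K_X\Bigr).$$

It suffices to show that $\omega$ contains a cscK metric for small $\varepsilon$.

*Claim.* There is a constant $B\ge0$ such that $j_{\chi_0}(V)\ge-B\,\omega^p\cdot V$ for all $\varepsilon\in(0,1]$ and all $V$.

To see this, write

$$P_V(\varepsilon):=\omega^p\cdot V=\sum_{i=0}^pa_i\varepsilon^i,\qquad a_i=\binom pi\,\eta^{p-i}\cdot\chi_0^i\cdot V\ge0 .$$

Then $p\,\chi_0\cdot\omega^{p-1}\cdot V=P_V'(\varepsilon)$, and consequently

$$\frac{j_{\chi_0}(V)}{\omega^p\cdot V}=\frac{P_X'}{P_X}-\frac{P_V'}{P_V}.$$

The polynomial $P_X$ has no constant term, so $P_X'/P_X\ge1/\varepsilon$. On the other hand, (1) gives

$$\varepsilon P_V'-P_V=\sum_i(i-1)\,a_i\varepsilon^i\le B_1\,\varepsilon^2\deg V$$

with a constant $B_1$ which is independent of $V$ and $\varepsilon$. By the Lemma, $P_V\ge a_1\varepsilon\ge c\,\varepsilon\deg V$. Hence $P_V'/P_V\le1/\varepsilon+B_1/c$, and the claim holds with $B:=B_1/c$.

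Now put $C:=1+(2B+1)/t_1$. This constant does not depend on $\varepsilon$. From $t_1K_X=(1+\varepsilon)\chi_0-\omega$ we obtain

$$\chi:=K_X+C\omega=\frac{1+\varepsilon}{t_1}\,\chi_0+\Bigl(1+\frac{2B}{t_1}\Bigr)\,\omega .$$

This class is Kähler. For a proper subvariety $V$ the claim yields

$$j_\chi(V)\ge\Bigl(-\frac{2B}{t_1}+(n-p)\Bigl(1+\frac{2B}{t_1}\Bigr)\Bigr)\,\omega^p\cdot V\ge\omega^p\cdot V .$$

Thus conditions (a) and (b) of the Lemma in sec. 2 are satisfied. Condition (c) holds for small $\varepsilon$ by the Corollary in sec. 5. $\square$

## 8. Numerically equivalent classes on surfaces

On a surface every numerically trivial direction leads to a uniformly collapsing class.

**Proposition.** *Let $X$ be a smooth projective surface whose Picard number is smaller than $h^{1,1}(X)$. Then every ample class $L$ is numerically equivalent to the class of a cscK metric.*

*Proof.* By the Lefschetz theorem on $(1,1)$-classes the assumption forces $h^{2,0}(X)>0$. So $X$ has an effective canonical divisor. If this divisor is zero, then $L$ itself contains a Ricci flat metric [Y].

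Otherwise choose a class $\tau\ne0$ with $\tau\equiv0$. By the Hodge index theorem $\tau^2<0$. Put $s_0:=(-L^2/\tau^2)^{1/2}$. We have $(L+s\tau)^2=L^2+s^2\tau^2$, and $(L+s\tau)\cdot V=L\cdot V$ for every curve $V$.

By Theorem 1 of sec. 1 the class $L+s\tau$ is Kähler for $0\le s<s_0$. Hence $\eta:=L+s_0\tau$ is uniformly collapsing, and $K_X\cdot\eta=K_X\cdot L>0$. By the Boundary Theorem, $L+s\tau$ contains a cscK metric if $s<s_0$ is close to $s_0$. $\square$

*Remark.* Ross [R] showed that $C\times C$ has ample classes without cscK metrics if the curve $C$ is a simple branched cover of the line whose degree is small compared with its genus. Such curves move in families of positive dimension. The Picard number of $C\times C$ equals $h^{1,1}$ only if the Jacobian of $C$ is isogenous to a power of an elliptic curve with complex multiplication, and this happens for at most countably many $C$.

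So there are numerically equivalent Kähler classes of which one contains a cscK metric and the other does not. The numerical invariance behind the theorem of [H-M] therefore fails for the scalar curvature.

## 9. Proof of the Existence Theorem

In higher dimensions a numerically trivial direction also changes the volumes of subvarieties of intermediate dimension. For the direction provided by sec. 3 these volumes can be computed, and the volume of $X$ is the first to vanish.

**Lemma.** *Let $X$ be a smooth projective variety of dimension $n\ge2$, let $H$ be an ample class and let $\theta$ be a nef divisor class with $\theta^n>0$. Assume that there is a class $\rho$ with $\rho^2=0$ and $\rho\equiv\theta$. For $\varepsilon>0$ set*

$$\gamma_s:=\varepsilon H+\theta+s\,(\theta-\rho).$$

*If $\varepsilon$ is sufficiently small, then there is an $s_0>0$ such that $\gamma_s$ is Kähler for $0\le s<s_0$ and $\gamma_{s_0}$ is uniformly collapsing.*

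*Proof.* Put $L_s:=\varepsilon H+(1+s)\theta$, so that $\gamma_s=L_s-s\rho$. For every subvariety $V$ the class $L_s^{p-1}\cdot V$ is a real linear combination of classes of curves. Using first $\rho^2=0$ and then $\rho\equiv\theta$, we get

$$\gamma_s^p\cdot V=L_s^p\cdot V-sp\,\rho\cdot L_s^{p-1}\cdot V=L_s^p\cdot V-sp\,\theta\cdot L_s^{p-1}\cdot V. \tag{3}$$

Let $s_1:=2/(2n-3)$ and $0\le s\le s_1$. The class $L_s-(1+s)\theta$ is ample, so $(1+s)\,\theta\cdot L_s^{p-1}\cdot V\le L_s^p\cdot V$. If $V$ is proper, then $p\le n-1$, and (3) gives

$$\gamma_s^p\cdot V\ge\Bigl(1-\frac{(n-1)s}{1+s}\Bigr)L_s^p\cdot V\ge\frac1{2n-1}\,L_0^p\cdot V. \tag{4}$$

For $V=X$ formula (3) shows that

$$\lim_{\varepsilon\to0}\gamma_{s_1}^n=(1+s_1)^{n-1}\bigl(1-(n-1)s_1\bigr)\,\theta^n=-\frac{(1+s_1)^{n-1}}{2n-3}\,\theta^n<0 .$$

Let $\varepsilon$ be so small that $\gamma_{s_1}^n<0$. Since $\gamma_0=L_0$ is ample, the function $s\mapsto\gamma_s^n$ has a first zero $s_0$ in the interval $(0,s_1)$. By (4) the path $\gamma_s$, $0\le s<s_0$, stays in $\mathcal P$. It starts in the Kähler cone, so by Theorem 1 of sec. 1 it consists of Kähler classes. Its end point $\gamma_{s_0}$ is nef, has volume zero and satisfies (4). As $L_0$ is ample, $\gamma_{s_0}$ is uniformly collapsing. $\square$

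*Proof of the Existence Theorem.* For curves the statement follows from uniformisation, so let $n\ge2$. The differential of $f$ has rank $n$ at a general point. Hence some translation invariant $n$-form on $A$ pulls back to a non-zero section of the canonical bundle of $X$. Let $D$ be its divisor. If $D=0$, then every Kähler class contains a Ricci flat metric [Y]. So assume that $D\ne0$.

The class $\theta:=f^*\Theta$ is nef, and $\theta^n>0$ because $f$ is generically finite. Let $\rho$ be the pull back of the class which is given by the Proposition in sec. 3. Then $\rho^2=0$, and $\rho\equiv\theta$ by the projection formula.

For large $m$ apply the Lemma with $\varepsilon=1/m$. The class $\eta:=\gamma_{s_0}$ is uniformly collapsing, and in particular $K_X\cdot\eta^{n-1}=D\cdot\eta^{n-1}>0$. By part (i) of the Boundary Theorem, $\gamma_s$ contains a cscK metric if $s<s_0$ is close to $s_0$. The same is then true of

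$$m\gamma_s=H+m\theta+ms\,(\theta-\rho)\equiv H+mf^*\Theta .\qquad\square$$

*Proof of the Corollary in the introduction.* Let $t_1,\dots,t_n$ be a transcendence basis of the function field $\mathbb C(Y)$. Choose pairwise non-isogenous elliptic curves $E_i:\ y^2=q_i(x)$, $i=1,\dots,n$. Let $Y'$ be the normalisation of $Y$ in the field

$$\mathbb C(Y)\bigl(\sqrt{q_1(t_1)},\dots,\sqrt{q_n(t_n)}\bigr).$$

Its degree over $Y$ is at most $2^n$, and there is a dominant rational map from $Y'$ to $A:=E_1\times\dots\times E_n$.

If a smooth projective variety $X$ of dimension $n$ dominates $Y'$, then it dominates $A$. A rational map from a smooth variety to an abelian variety is a morphism. So $X\to A$ is a generically finite morphism, and the Existence Theorem applies. $\square$

*Remark.* For $n\ge2$ the class $\theta-\rho$ is numerically trivial and non-zero. Hence the classes $\gamma_s$ with $s>0$ are not real divisor classes, and the theorem makes no assertion about the K-stability of the polarisation $H+mf^*\Theta$ itself. It also says nothing about varieties birational to a non-cyclic abelian variety, such as the cube of an elliptic curve. By the Proposition in sec. 3, the class $\rho$ does not exist on such an abelian variety.
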